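\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=28mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\op}{\mathrm{op}}
\newcommand{\RS}{\mathrm{RS}}
\newcommand{\AGS}{\mathrm{AGS}}
\newcommand{\cG}{\mathcal G}
\newcommand{\sP}{\mathsf P}
\newcommand{\sm}{\mathsf m}
\newcommand{\eps}{\epsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Law}{Law}

\begin{document}

\title[The Hopfield model with prescribed overlaps]{Thermodynamic limit and storage capacity of the Hopfield model with prescribed overlaps}
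\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the pressure of the Hopfield model with $K\sim\alpha N$ patterns converges for every centered pattern law of finite variance, and that this condition is necessary. Convergence persists when an arbitrary Lipschitz potential acts on the magnetization and on finitely many Mattis overlaps. The limit is a variational formula built from one functional of the Gaussian model. For binary patterns we obtain the limiting energy profile around a stored pattern, and we show that near the pattern it rises at least as fast as its replica-symmetric approximation. Consequently, at every load up to and slightly beyond the Amit--Gutfreund--Sompolinsky value $\alpha_{\AGS}=0.1379\ldots$, every pattern is surrounded by an extensive energy barrier and lies within Hamming distance $0.023N$ of a local minimum. The best earlier rigorous bound that we know for binary patterns is $0.113$. The main new tool is an isoperimetric estimate for the cavity field. We do not prove an upper bound on the capacity.
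\end{abstract}

\maketitle

\section{Introduction}

The study of a disordered system in the thermodynamic limit raises three questions: whether the pressure converges, what its limit is, and which states the system has. For the Sherrington--Kirkpatrick model the first was answered by Guerra and Toninelli~\cite{GT02}. For the Hopfield model~\cite{Hop82} with $N$ neurons and $K\sim\alpha N$ patterns, the first two were answered only this year.

Barra and Durante~\cite{BD} proved that the quenched pressure converges for Gaussian and for Rademacher patterns in a uniform field. Ali, Boursier, Chen, Ho, Issa and Mourrat~\cite{ABCHIM} identified the zero-field Rademacher limit by a Parisi formula and showed that one retained binary pattern suffices. For Gaussian patterns, formulas also appear in~\cite{CCM,OAI}. The arguments of~\cite{BD,ABCHIM} rest on recent work on non-convex spin glasses~\cite{BM,CHI}.

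These results concern two pattern laws, and the pressure is known to depend on the law. They also concern the unconstrained pressure, which does not see metastable states. The states that make the model a memory are predicted to be metastable once $\alpha$ exceeds about $0.05$. Amit, Gutfreund and Sompolinsky~\cite{AGS85,AGS87} found by a replica-symmetric computation that they exist at zero temperature up to $\alpha_{\AGS}=0.1379\ldots$, and replica symmetry breaking is predicted to raise this value~\cite{CAG86,SK94}.

Rigorous results on this threshold have stayed well below $\alpha_{\AGS}$. Energy barriers around the patterns were established up to the load $0.056$ by Newman~\cite{New88}, $0.071$ by Loukianova~\cite{Lou97} and $0.08$ by Talagrand~\cite{Tal98}. Feng, Shcherbina and Tirozzi~\cite{FST01} obtained fixed points near a pattern up to $0.113$. Stojnic~\cite{Sto24} analyzed the constrained ground-state problem by lifted random duality, a Gaussian comparison scheme. Its first level gives $\alpha_{\AGS}$ for the existence of an energy well, and $0.12949$ for a barrier above the energy of the pattern itself. A numerical evaluation of its second level gives $0.138186$ for the well. Two obstacles separate such evaluations from a proof. A comparison that bounds the energy profile from one side does not show that the profile has a well. Moreover, binary patterns cannot in general be replaced by Gaussian ones.

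We extend the convergence theorem of~\cite{BD} to all pattern laws for which it can hold, and to arbitrary Lipschitz potentials on finitely many overlaps (Theorem~\ref{thm:main}). This gives the limiting energy profile around a binary pattern, which we compare with the replica-symmetric one (Theorem~\ref{thm:profile}). We deduce that the storage capacity is strictly larger than $\alpha_{\AGS}$ (Theorem~\ref{thm:capacity}).

The convergence proof uses the \emph{finite-pattern extraction} of~\cite{BD,ABCHIM}. We make it uniform in the potential and valid for asymmetric laws, and we remove all moment assumptions beyond the second. The remaining Gaussian bulk is studied at prescribed magnetizations, as in~\cite{BM,ABCHIM,OAI}. Large deviations of Mattis overlaps in a different class of spin glasses are treated in~\cite{CI}.

The capacity proof uses three further estimates. The first is an \emph{isoperimetric cavity bound}. The cavity field of a site is an odd Lipschitz function of one row of the disorder, so its tails are at most Gaussian, whether or not replica symmetry holds. This bounds the \emph{slope} of the profile by the replica-symmetric slope. The second is a \emph{local universality} theorem: near a stored pattern, the other binary patterns act exactly as Gaussian ones. The third is a \emph{strict inequality} between the true and the replica-symmetric profiles, derived from the formula of~\cite{ABCHIM}.

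Section~\ref{sec:model} states the results and Section~\ref{sec:prelim} lists the tools. Sections~\ref{sec:gauss} and~\ref{sec:general} prove convergence. Section~\ref{sec:profile} treats the Gaussian profile, and Sections~\ref{sec:univ} and~\ref{sec:closing} treat binary patterns. Section~\ref{sec:discussion} describes what remains open.

\section{Models and main results}\label{sec:model}

Let $\Sigma_N:=\{-1,1\}^N$. Throughout, $\beta>0$, $K=K(N)$ and $K/N\to\alpha\in(0,\infty)$. We write $\phi$ and $\Phi$ for the standard normal density and distribution function, $\gamma$ for the standard Gaussian measure, and $Y,Y'$ for independent standard Gaussian variables or vectors. The letters $G$ and $\varepsilon$ denote matrices with independent standard Gaussian and Rademacher entries.

For an $N\times K$ matrix $J$ with columns $J^\mu$ and rows $J_i$, put
\[
H_N(\sigma;J):=-\frac{\norm{J^T\sigma}^2}{2N},\qquad
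m_0(\sigma):=\frac1N\sum_i\sigma_i,\qquad
m_\mu(\sigma):=\frac{J^\mu\cdot\sigma}N .
\]
A \emph{potential} is a map $V:\Sigma_N\to[-\infty,\infty)$ that is not identically $-\infty$. We set
\[
f^V_N(J):=\frac1N\log\sum_{\sigma\in\Sigma_N}e^{-\beta H_N(\sigma;J)+V(\sigma)},
\]
and write $f^A_N$ when $V=0$ on a set $A$ and $V=-\infty$ elsewhere.

Given a partition $I_1,\dots,I_D$ of the sites and $v_1,\dots,v_D\in[-1,1]$, let
\[
S:=\Big\{\sigma:\sum_{i\in I_j}\sigma_i=v_j|I_j|\text{ for all }j\Big\},\qquad
\nu_S:=\sum_j\frac{|I_j|}N\delta_{v_j}.
\]
If $S$ is nonempty we call it a \emph{slice} with $D$ cells. Proposition~\ref{prop:G} constructs a continuous function $\cG$ on the probability measures on $[-1,1]$, depending only on $\alpha$ and $\beta$, such that $\E f^S_N(G)-\cG(\nu_S)\to0$.

\subsection{Main results}

Let the entries of $J$ be independent with law $\sP$. For $k\ge0$ and a Lipschitz function $U:\R^{k+1}\to\R$, let
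\[
\widehat A_N(U):=\frac1N\log\sum_{\sigma\in\Sigma_N}
\exp\big\{-\beta H_N(\sigma;J)+NU(m_0(\sigma),\dots,m_k(\sigma))\big\}.
\]
Let $\xi_1,\xi_2,\dots$ be independent with law $\sP$, and let $\mathcal V$ be the set of measurable functions $v=v(\xi_1,\xi_2,\dots)$ with values in $[-1,1]$. Put $\hat v_0:=\E v$ and $\hat v_a:=\E\xi_av$ for $a\ge1$.

\begin{theorem}[Thermodynamic limit]\label{thm:main}
If $\sP$ is centered with unit variance, then $\widehat A_N(U)$ converges in $L^1$ to
\begin{equation}\label{eq:main}
\sup_{v\in\mathcal V}\Gamma(v),\qquad
\Gamma(v):=\cG(\Law v)+\frac\beta2\sum_{a\ge1}\hat v_a^2+U(\hat v_0,\dots,\hat v_k).
\end{equation}
If $\sP$ has infinite second moment or nonzero mean, then $\widehat A_N(0)\to\infty$ in probability.
\end{theorem}

Any other positive finite variance is absorbed in $\beta$. The case $U=hm_0$, with $\sP$ Gaussian or Rademacher, is the convergence statement of~\cite[Theorem~2.1]{BD}. As $U$ varies, \eqref{eq:main} is a quenched Laplace principle for the overlaps.

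The remaining results concern Rademacher patterns. For $m\in[0,1]$ let $d_N(m):=\lfloor(1-m)N/2\rfloor$, and let $S^\mu_N(m)$ be the Hamming sphere of radius $d_N(m)$ around the pattern $\varepsilon^\mu$. The \emph{energy profile} around this pattern is
\[
e^\mu_N(m):=-\frac1N\min_{\sigma\in S^\mu_N(m)}H_N(\sigma;\varepsilon).
\]
Larger values mean lower energy. Let $\sm(t):=2\Phi(t)-1$ for $t\ge0$, and let $t(m)$ be its inverse. Put $I(m):=2\phi(t(m))$ and $I(1):=0$, so that $I'(m)=-t(m)$. The replica-symmetric profile is
\[
e_{\RS}(\alpha,m):=\tfrac12m^2+\tfrac12\big(\sqrt\alpha+I(m)\big)^2 .
\]
Define also
\begin{equation}\label{eq:M}
\mathcal M_\alpha:=\Big\{m\in[0,1]:(2m-1)\alpha\ge\Big(1-\frac2\pi\Big)\big(\sqrt\alpha+I(m)\big)^2\Big\}.
\end{equation}
Since $I$ decreases, this is an interval of positive length ending at $1$.

\begin{theorem}[Energy profile]\label{thm:profile}
There is a continuous function $e(\alpha,m)$ such that, for every $\eps>0$, some $c>0$ and all large $N$,
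\begin{equation}\label{eq:profconc}
\Prob\Big(\max_{\mu\le K}\sup_{m\in[0,1]}|e^\mu_N(m)-e(\alpha,m)|>\eps\Big)\le e^{-cN}.
\end{equation}
On $\mathcal M_\alpha$, the difference $e_{\RS}(\alpha,m)-e(\alpha,m)$ is nonincreasing in $m$. It vanishes at $m=1$ and is strictly positive elsewhere on $\mathcal M_\alpha$.
\end{theorem}

Put $\chi(t):=\sm(t)/t-2\phi(t)$. The zero-temperature equations of~\cite{AGS85,AGS87} reduce to $\chi(t)=\sqrt\alpha$, with retrieval overlap $\sm(t)$. Thus
\[
\alpha_{\AGS}:=\max_{t>0}\chi(t)^2=0.1379\ldots
\]
For $\alpha\le\alpha_{\AGS}$ let $t_\alpha$ be the largest solution of $\chi(t)=\sqrt\alpha$. We say that there is a \emph{barrier at $(m_-,m_+)$}, where $m_-<m_+$, if for some $\eta,c>0$ and all large $N$, with probability at least $1-e^{-cN}$,
\begin{equation}\label{eq:barrier}
\min_{S^\mu_N(m_-)}H_N\ \ge\ \min_{S^\mu_N(m_+)}H_N+\eta N\qquad\text{for every }\mu\le K .
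\end{equation}
On this event, every minimizer of $H_N$ in the Hamming ball $B^\mu_N$ bounded by $S^\mu_N(m_-)$ lies in the interior of the ball. It is therefore stable under all single spin flips.

\begin{theorem}[Storage capacity]\label{thm:capacity}$\,$
\begin{enumerate}[label=\textup{(\alph*)}]
\item There is $\alpha_1>\alpha_{\AGS}$ such that for every $\alpha\in(0,\alpha_1)$ there is a barrier at some $(m_-,m_+)$ with $m_->\sm(2)$. In particular, every pattern is within Hamming distance $0.023N$ of a local minimum.
\item If $\alpha<\alpha_{\AGS}$, one can take $m_+=\sm(t_\alpha)$. The minimizers in $B^\mu_N$ then have overlap at least $\sm(t_\alpha)-o(1)$ with $\varepsilon^\mu$, in probability and uniformly in $\mu$.
\item If $\alpha\le0.129$, there is a barrier at $(\sm(1.8),1)$. In particular, a sequence of single flips that starts at a pattern and never raises the energy stays within distance $0.036N$ of that pattern.
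\end{enumerate}
\end{theorem}

\begin{corollary}[Metastability]\label{cor:meta}
Let $\alpha<\alpha_1$ and $\beta\ge2\eta^{-1}\log2$, and suppose that~\eqref{eq:barrier} holds. Start a single-flip Markov chain that is reversible for the Gibbs measure from the Gibbs measure conditioned on $B^\mu_N$. The probability that it leaves $B^\mu_N$ within $T$ steps is at most $Te^{-\beta\eta N/2}$.
\end{corollary}

\section{Preliminaries}\label{sec:prelim}

We use the following standard facts~\cite{BLM13,LT91,Ver18}. In \ref{T:var}--\ref{T:op}, $X$ is an $N\times K$ matrix with independent centered entries, each of which is standard Gaussian or bounded by $M\ge1$.
\begin{enumerate}[label=\textup{(T\arabic*)},leftmargin=*]
\item\label{T:var} \emph{Convex Poincar\'e inequality.} If $\varphi$ is convex, then $\Var\varphi(X)\le4M^2\E\norm{\nabla\varphi(X)}^2$.
\item\label{T:conc} \emph{Talagrand's inequality.} If all entries are bounded and $\varphi$ is convex and $L$-Lipschitz, then $\Prob(|\varphi(X)-\E\varphi(X)|>s)\le Ce^{-cs^2/(ML)^2}$, with universal $c,C$.
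\item\label{T:op} \emph{Operator norm.} $\Prob(\norm X_\op>C\sqrt N)\le2e^{-N}$ and $\E\norm X_\op^4\le CN^2$, where $C$ depends on $M$ and $\sup_NK/N$.
\item\label{T:SF} \emph{Sudakov--Fernique inequality.} If two centered Gaussian processes satisfy $\E(Z_s-Z_t)^2\le\E(Z'_s-Z'_t)^2$ for all $s,t$, then $\E\sup Z\le\E\sup Z'$.
\item\label{T:iso} \emph{Gaussian isoperimetry.} If $\varphi:\R^K\to\R$ is $1$-Lipschitz and $\varphi(Y)$ has median $0$, then $\Prob(\varphi(Y)\ge\theta)\le1-\Phi(\theta)$ for $\theta>0$.
\end{enumerate}
The function $f^V_N$ is convex in $J$, and its gradient $\beta N^{-2}\omega(\sigma\sigma^T)J$, with $\omega$ the Gibbs measure, has Hilbert--Schmidt norm at most $\beta\norm J_\op/N$. Hence
\begin{equation}\label{eq:var}
\Var f^V_N(X)\le C/N\qquad\text{uniformly in }V.
\end{equation}

\subsection{Two continuity estimates}

\begin{lemma}\label{lem:hamming}
If every point of $A$ is within Hamming distance $\eps N$ of $A'$, then
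\[
f^A_N(J)\le f^{A'}_N(J)+2\sqrt\eps\,\big(1+\beta\norm J_\op^2/N\big).
\]
\end{lemma}

\begin{proof}
We may assume $0<\eps\le1$. Map each $\sigma\in A$ to a nearest $\sigma'\in A'$. A point has at most $(e/\eps)^{\eps N}\le e^{2\sqrt\eps N}$ preimages. Also $|H_N(\sigma)-H_N(\sigma')|\le\norm J_\op^2\norm{\sigma-\sigma'}\norm{\sigma+\sigma'}/(2N)\le2\sqrt\eps\norm J_\op^2$.
\end{proof}

With only two moments, $\norm J_\op$ can be much larger than $\sqrt N$. We use instead the norm $\norm J_*:=\max_{\sigma\in\Sigma_N}\norm{J^T\sigma}$. Bounds of the following type are known; see~\cite{RV18}.

\begin{lemma}\label{lem:heavy}
If $W$ has i.i.d.\ centered entries of variance $s^2$, then $\E\norm W_*^2\le Cs^2N(N+K)$, with $C$ universal.
\end{lemma}

\begin{proof}
We have $\norm W_*=\sup_{\norm z=1}\sum_i|W_i\cdot z|$ and $\E|W_i\cdot z|\le s$. Symmetrization over the rows and the contraction principle~\cite{LT91} give
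\[
\E\norm W_*\le Ns+2\,\E\Big\|\sum_i\tau_iW_i\Big\|\le Ns+2s\sqrt{NK},
\]
where the $\tau_i$ are independent signs. Replacing a row $W_i$ by $W_i'$ changes $\norm W_*$ by at most $\norm{W_i-W_i'}$. The Efron--Stein inequality therefore gives $\Var\norm W_*\le s^2NK$.
\end{proof}

\subsection{Results on Gaussian models}

The Hubbard--Stratonovich identity reads
\begin{equation}\label{eq:HS}
e^{Nf^V_N(J)}=\sum_\sigma e^{V(\sigma)}\int_{\R^K}e^{\sqrt{\beta/N}\,\sigma^TJz}\,\gamma(dz).
\end{equation}

\begin{proposition}[{\cite[Proposition~4.2 and Lemma~4.6]{BD}}]\label{prop:BD}
Let all loads lie in a fixed compact subinterval of $(0,\infty)$. There is $C$, independent of $N$ and $V$, with the following properties. Restricting the integral in~\eqref{eq:HS} to $[-L,L]^K$, with $L\ge4$, lowers $\E f^V_N(G)$ by at most $CL^{-2}$. Adding $l$ columns to $G$ changes $\E f^V_N(G)$ by at most $Cl/N$.
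\end{proposition}

These bounds are stated in~\cite{BD} for finite $V$. Since $C$ does not depend on $V$, they extend to our potentials by monotone convergence.

\begin{theorem}[Ho; Chen--Ho--Issa {\cite[Theorem~1.1]{CHI}}]\label{thm:CHI}
Let $\mu$ be a compactly supported probability measure on $\R^p$, and let $\psi$ be a polynomial on $\R^{p\times p}$ with $\psi(0)=0$. Suppose that $X_n$ is a centered Gaussian process on $\R^{p\times n}$ with $\E X_n(s)X_n(s')=n\psi(ss'^T/n)$. Then
\[
\frac1n\E\log\int\exp\Big\{X_n(s)-\frac n2\psi(ss^T/n)\Big\}\,\mu^{\otimes n}(ds)
\]
has a finite limit.
\end{theorem}

The support is taken in the unit ball in~\cite{CHI}; the general case follows by scaling. The next result is used only in Section~\ref{sec:strict}.

\begin{theorem}[{\cite[Theorem~1.3 with $k=1$]{ABCHIM}}]\label{thm:ABCHIM}
The limit $A^G(\beta,h)$ of $\E f^{hNm_0}_N(G)$ equals
\[
\log2+\sup_{\mathsf r>0}\inf_\zeta\Big\{\alpha\Big(\log\mathsf r-\frac{\mathsf r^2-1}2\Big)+u(0,h)+\frac\alpha2\int_0^1\Big(\frac1{D_\zeta(s)}-\frac1{1-s}\Big)ds\Big\}.
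\]
Here $\zeta$ ranges over the probability measures with compact support in $[0,1)$, $D_\zeta(s):=\int_s^1\zeta([0,s'])\,ds'$, and $u$ solves
\[
-\partial_su=\tfrac12\alpha\beta\mathsf r^2\big(\partial_y^2u+\zeta([0,s])(\partial_yu)^2\big),\qquad u(1,y)=\log\cosh y .
\]
\end{theorem}

\section{Gaussian bulks with prescribed magnetizations}\label{sec:gauss}

Limits on slices are also obtained in~\cite{BM,ABCHIM}, and constrained blocks are used in~\cite{OAI}. We derive the uniform statement that we need from Theorem~\ref{thm:CHI}. Below, $W_1$ is the Wasserstein distance.

\begin{proposition}\label{prop:G}
There is a function $\cG$ with $|\cG(\nu)-\cG(\nu')|\le CW_1(\nu,\nu')^{1/2}$ such that, for every $D$,
\[
\sup_S\big|\E f^S_N(G)-\cG(\nu_S)\big|\to0,
\]
where the supremum is over all slices with at most $D$ cells.
\end{proposition}

\begin{proof}
A \emph{template} of order $b$ is a vector $w\in\{-1,-1+2/b,\dots,1\}^b$, and $\nu_w:=b^{-1}\sum_l\delta_{w_l}$. Every $\nu$ is within distance $4/b$ of some such $\nu_w$. Cut the sites into $n_b:=\lfloor N/b^2\rfloor$ blocks, each made of $b$ groups of $b$ sites labelled $1,\dots,b$. Let $T_N(w)$ be the set of configurations whose sum over each group with label $l$ is $bw_l$, the leftover spins being $+1$.

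\emph{Step 1: $\E f^{T_N(w)}_N(G)$ has a limit $\ell(w)$.} We follow the blocking argument of~\cite[Section~4]{BD}. First let $N=dn$ and $K=an$, where $b^2$ divides $d$, and restrict $z$ to $[-L,L]^K$. Arrange $(\sigma,z)$ into a matrix $s$ whose $n$ columns each contain $d$ visible and $a$ hidden coordinates. The process $\sqrt{\beta/N}\sigma^TGz$ has covariance $n\psi(ss'^T/n)$, where
\[
\psi(Q):=\frac\beta d\Big(\sum_{j\le d}Q_{jj}\Big)\Big(\sum_{j>d}Q_{jj}\Big).
\]
For Ising $\sigma$ we have $\frac n2\psi(ss^T/n)=\frac\beta2\norm z^2$. Let $\mu$ be the product of the uniform measure on $T_d(w)$ and $a$ copies of the probability measure on $[-L,L]$ proportional to $e^{\beta z^2/2}\gamma(dz)$. Up to the $n$-th power of a constant, the truncated partition function is then the integral in Theorem~\ref{thm:CHI}. So the truncated pressure converges. By Proposition~\ref{prop:BD}, letting $L\to\infty$, the untruncated pressure converges too.

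For general $N$, deleting fewer than $d$ sites moves $G^T\sigma$ by at most $\sqrt d\norm G_\op$, so it changes the mean pressure by $O(N^{-1/2})$. Changing the load to $a/d$ costs at most $C|\alpha-a/d|+o(1)$ by Proposition~\ref{prop:BD}. Letting $a/d\to\alpha$ proves the claim, with a limit that depends on $K(N)$ only through $\alpha$.

\emph{Step 2: comparison with a slice.} We show that, for fixed $b$ and $D$ and uniformly in $S$,
\begin{equation}\label{eq:template}
\big|\E f^S_N(G)-\E f^{T_N(w)}_N(G)\big|\le C\big(W+b^{-1/2}\big)^{1/2}+o(1),\qquad W:=W_1(\nu_S,\nu_w),
\end{equation}
where $C$ does not depend on $b$ or $D$.

Let $(\pi_{jl})$ be a coupling of the weights $|I_j|/N$ and $1/b$ with $\sum\pi_{jl}|v_j-w_l|=W$. The rows of $G$ are exchangeable, so we may move the groups without changing the law of the pressure. Place $\lfloor n_bb\,\pi_{jl}\rfloor$ groups with label $l$ inside $I_j$. At most $(D+1)b^2$ sites remain; fill them with the other groups and the leftover spins. Call the resulting set $T$. Each point of $T$ is within distance $NW+O(1)$ of $S$, so Lemma~\ref{lem:hamming} gives one half of~\eqref{eq:template}.

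For the other half, let $\Pi$ be an independent uniform permutation that preserves every cell, and fix $\sigma\in S$. The sum of $\sigma$ over a permuted group inside $I_j$ has mean $bv_j$ and variance at most $b$. So the mean distance from $\sigma$ to $\Pi T$ is at most $\frac N2(W+b^{-1/2})+O(1)$. Put $\eps:=W+2b^{-1/2}$. For large $N$, this distance is at most $\eps N$ with probability at least $\frac12$.

Hence, with probability at least $\frac13$, the $\eps N$-neighbourhood of $\Pi T$ carries at least a quarter of the Gibbs measure on $S$. On this event Lemma~\ref{lem:hamming} gives
\[
f^S_N(G)\le f^{\Pi T}_N(G)+2\sqrt\eps\,(1+\beta\norm G_\op^2/N)+N^{-1}\log4 .
\]
The law of $f^{\Pi T}_N(G)$ does not depend on $\Pi$. By~\eqref{eq:var} and \ref{T:op}, the inequality passes to the means, with a constant in place of $\norm G_\op^2/N$ and an error $o(1)$. This proves~\eqref{eq:template}.

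\emph{Step 3: conclusion.} Let $w,w'$ have orders $b,b'$. Applying~\eqref{eq:template} to both along slices with $\nu_S\to\nu_w$ gives
\[
|\ell(w)-\ell(w')|\le C\big(W_1(\nu_w,\nu_{w'})+b^{-1/2}+b'^{-1/2}\big)^{1/2}.
\]
So $\ell(w)$ converges when $b\to\infty$ and $\nu_w\to\nu$. Call the limit $\cG(\nu)$; it has the stated continuity. There are finitely many templates of each order, so \eqref{eq:template} gives $\limsup_N\sup_S|\E f^S_N(G)-\cG(\nu_S)|\le Cb^{-1/4}$ for every $b$.
\end{proof}

\section{General patterns: extraction and the thermodynamic limit}\label{sec:general}

\subsection{Extraction under an arbitrary potential}

Let $J^{(r)}$ be obtained from $J$ by keeping the first $r$ columns and replacing the others by independent Gaussian columns. The sector decomposition and the collective replacement in the next proof are adapted from~\cite[Section~6]{BD}; see also~\cite{ABCHIM}.

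\begin{proposition}\label{prop:extract}
Let $\sP$ be centered, of unit variance and supported in $[-M,M]$. There is $C$, independent of $r$, such that for all large $r$
\[
\limsup_N\ \sup_V\big|\E f^V_N(J)-\E f^V_N(J^{(r)})\big|\le Cr^{-1/2}.
\]
\end{proposition}

\begin{proof}
All estimates below are uniform in $V$. Let $\omega$ be the Gibbs measure of $(\sigma,z)$ defined by~\eqref{eq:HS}. Given $\sigma$, the vector $z$ is Gaussian with identity covariance, and its mean has norm at most $\sqrt\beta\norm J_\op$. By \ref{T:op} there is $\Lambda$, independent of $r$, such that $\omega(\norm z^2\le\Lambda N)\to1$ in probability, both for $J$ and for $J^{(r)}$.

Take $r\ge\Lambda$ and $\delta:=\sqrt{\Lambda/r}$. For a set $E$ of $r$ column indices let
\[
\mathcal D_E:=\big\{z:\norm z^2\le\Lambda N,\ |z_\mu|\le\delta\sqrt N\text{ for }\mu\notin E\big\}.
\]
These sets cover the ball $\{\norm z^2\le\Lambda N\}$. Let $F_E$ be the pressure with $z$ restricted to $\mathcal D_E$, and write $F$ and $\mathcal D$ when $E=\{1,\dots,r\}$. Each $F_E$ is convex and $\sqrt{\beta\Lambda/N}$-Lipschitz in the matrix.

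\emph{Step 1: the original model.} There are at most $K^r$ sets $E$, so $f^V_N(J)-\max_EF_E(J)\to0$ in probability. All the $F_E(J)$ have the same law. By \ref{T:conc} and a union bound, $\max_EF_E(J)-\E F(J)\to0$ in probability. With~\eqref{eq:var} this gives $\E f^V_N(J)-\E F(J)\to0$.

\emph{Step 2: the mixed model.} The joint law of $(J^{(r)},\sigma,z)$ is invariant under a simultaneous rotation of the last $K-r$ columns and the last $K-r$ coordinates of $z$. Hence, for $\mu>r$,
\[
\E\,\omega\big(z_\mu^4\,;\,\norm z^2\le\Lambda N\big)\le3\Lambda^2N^2/(K-r)^2 .
\]
Markov's inequality and a union bound over $\mu$ show that $\omega(z\in\mathcal D)\to1$ in probability. Thus $f^V_N(J^{(r)})-F(J^{(r)})\to0$ in probability. Both terms have variance $O(1/N)$, so the difference of their means tends to zero.

\emph{Step 3: replacement.} Let $J(s)$ have the first $r$ columns of $J$, and columns $\sqrt sJ^\mu+\sqrt{1-s}\,G^\mu$ for $\mu>r$. Let $\omega_s$ be its Gibbs measure on $\Sigma_N\times\mathcal D$. Then
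\[
\frac d{ds}\E F(J(s))=\frac{\sqrt\beta}{2N^{3/2}}\sum_{i}\sum_{\mu>r}
\E\Big[\Big(\frac{J_i^\mu}{\sqrt s}-\frac{G_i^\mu}{\sqrt{1-s}}\Big)\omega_s(\sigma_iz_\mu)\Big].
\]
Let $g(x)$ be $\omega_s(\sigma_iz_\mu)$ as a function of $J_i^\mu=x$. By Gaussian integration by parts, the summand equals $s^{-1/2}\E[J_i^\mu g(J_i^\mu)-g'(J_i^\mu)]$. Since $\sP$ is centered with unit variance, Taylor's formula bounds its absolute value by $2Ms^{-1/2}\E\sup_{|x|\le M}|g''(x)|$.

Now $g''$ is $\beta s/N$ times the third cumulant of $\sigma_iz_\mu$. Moving $x$ within $[-M,M]$ changes the Gibbs density by a factor at most $e^{4M\sqrt\beta\delta}$, and $\delta\le1$. Therefore
\[
\sup_{|x|\le M}|g''(x)|\le8\beta sN^{-1}e^{4M\sqrt\beta}\,\omega_s(|z_\mu|^3).
\]
On $\mathcal D$ we have $\sum_{\mu>r}|z_\mu|^3\le\delta\Lambda N^{3/2}$. Summing over $i$ and $\mu$ and integrating in $s$,
\[
|\E F(J)-\E F(J^{(r)})|\le8M\beta^{3/2}e^{4M\sqrt\beta}\Lambda\delta .\qedhere
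\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

The functional $\Gamma$ is continuous on $\mathcal V$ for the $L^2$ norm, by Proposition~\ref{prop:G} and Bessel's inequality.

\emph{Step 1: finitely supported laws.} Fix $r>k$, and let $\widehat A^{(r)}_N$ be the pressure $\widehat A_N(U)$ computed with $J^{(r)}$. Group the sites into cells according to the value $x$ of $(J_i^1,\dots,J_i^r)$. The number $D$ of cells is bounded, and their proportions $\pi^N_x$ converge in probability to $\sP^{\otimes r}(\{x\})$.

The cube is the union of at most $(N+1)^D$ slices for this partition. On the slice with values $v(x)$, the overlaps are constant:
\[
m_0=\sum_x\pi^N_xv(x),\qquad m_a=\sum_x\pi^N_xx_av(x)\quad(1\le a\le r).
\]
Hence, with $G$ the Gaussian part of $J^{(r)}$,
\[
\widehat A^{(r)}_N=\max_S\Big\{f^S_N(G)+\frac\beta2\sum_{a=1}^rm_a^2+U(m_0,\dots,m_k)\Big\}+O\Big(\frac{\log N}N\Big).
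\]
By Lemma~\ref{lem:hamming}, the maximum of $|f^S_N(G)-\cG(\nu_S)|$ is controlled, to any given accuracy, by its maximum over a net of slices whose size does not depend on $N$. By Proposition~\ref{prop:G} and~\eqref{eq:var} it tends to zero in $L^1$. The admissible vectors $v$ become dense, so $\widehat A^{(r)}_N$ converges in $L^1$ to
\[
p_r:=\max\{\Gamma(v):v\text{ depends only on }\xi_1,\dots,\xi_r\}.
\]
Here we used that $\hat v_a=0$ for such $v$ and $a>r$. Martingale convergence gives $p_r\uparrow\sup_{\mathcal V}\Gamma$.

Now condition on the first $k$ columns, and regard their energy together with $NU$ as a potential. Applying~\eqref{eq:var} and Proposition~\ref{prop:extract} to the other columns gives $\limsup_N\E|\widehat A_N(U)-p_r|\le C(r-k)^{-1/2}$. Let $r\to\infty$.

\emph{Step 2: finite variance.} Let $\xi$ have law $\sP$. Let $\mathcal B_n$ be generated by the position of $\xi$ among the dyadic intervals of length $2^{-n}$ in $[-n,n)$ and the two remaining half-lines. For large $n$ put $\xi^{[n]}:=c_n\E[\xi\mid\mathcal B_n]$, with $c_n>0$ chosen to give unit variance. Then $\eta_n:=\norm{\xi-\xi^{[n]}}_{L^2}\to0$. Moreover $\xi^{[n]}$ generates $\mathcal B_n$ up to null sets, because the conditional means on distinct intervals are distinct.

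Apply this map to each entry of $J$ to obtain $J^{[n]}$. The pressures of the two matrices differ by at most
\[
\frac\beta{2N^2}\norm{J-J^{[n]}}_*\big(\norm J_*+\norm{J^{[n]}}_*\big)
+\frac{\operatorname{Lip}(U)}N\sum_{a=1}^k\sum_i\big|J_i^a-(J^{[n]})_i^a\big| .
\]
By Lemma~\ref{lem:heavy}, the mean of this quantity is at most $C\eta_n$, uniformly in $N$.

By Step 1, the pressure of $J^{[n]}$ converges to the supremum of $\Gamma_n(v)$ over functions $v$ of $(\xi_a^{[n]})_{a\ge1}$, where $\Gamma_n$ is defined with $\xi_a^{[n]}$ in place of $\xi_a$. The variables $\xi_a-\xi_a^{[n]}$ are orthogonal, so Bessel's inequality gives $\sup_{\mathcal V}|\Gamma_n-\Gamma|\le C\eta_n$. These classes of functions increase with $n$, and their union is dense in $\mathcal V$. So the suprema converge to $\sup_{\mathcal V}\Gamma$, which proves~\eqref{eq:main}.

\emph{Step 3: necessity.} Jensen's inequality for the uniform measure on $\Sigma_N$ gives $\widehat A_N(0)\ge\frac\beta{2N^2}\sum_{i,\mu}(J_i^\mu)^2$. This diverges in probability if the second moment is infinite. If the mean is nonzero, the configuration $(1,\dots,1)$ gives $\widehat A_N(0)\ge\frac\beta{2K}(N^{-1}\sum_{i,\mu}J_i^\mu)^2$, which diverges as well. \qed

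\section{Gaussian bulks: the ground-state profile}\label{sec:profile}

Let $n_-(\sigma)$ be the number of spins equal to $-1$, and put
\[
S_N(m):=\{\sigma:n_-(\sigma)=d_N(m)\},\qquad
R_N(m;J):=\frac1N\max_{\sigma\in S_N(m)}\norm{J^T\sigma}.
\]
The function $R_N(m;\cdot)$ is convex and $N^{-1/2}$-Lipschitz, so it has variance $O(1/N)$ for the matrices in \ref{T:var}. Also
\begin{gather}
0\le f^{S_N(m)}_N(J)-\tfrac\beta2R_N(m;J)^2\le\log2,\label{eq:zeroT}\\
|R_N(m;J)-R_N(m';J)|\le N^{-1/2}\norm J_\op\big(2|m-m'|+4/N\big)^{1/2}.\label{eq:equi}
\end{gather}

\begin{lemma}\label{lem:rho}
The variables $R_N(m;G)$ and $R_N(m;\varepsilon)$ converge in $L^2$, uniformly in $m$, to deterministic limits $\rho^G(m)$ and $\rho^R(m)$. Both limits are continuous in $(\alpha,m)$ and equal $\sqrt\alpha$ at $m=1$. Moreover $\rho^R(m)^2-\alpha$ is nondecreasing in $\alpha$.
\end{lemma}

\begin{proof}
Let $J$ be $G$ or $\varepsilon$, and take $U=-\lambda|m_0-m|$. Decompose $\Sigma_N$ according to $n_-$ and apply Lemma~\ref{lem:hamming}. Since $\sup_{\eps\ge0}(a\sqrt\eps-\lambda\eps)=a^2/(4\lambda)$, we get $\limsup_N\E|\widehat A_N(U)-f^{S_N(m)}_N(J)|\le C/\lambda$. By Theorem~\ref{thm:main}, $\E f^{S_N(m)}_N(J)$ therefore converges for every $\beta$. Divide~\eqref{eq:zeroT} by $\beta$ and let $\beta\to\infty$ to see that $\E R_N^2$ converges. The variance bound and~\eqref{eq:equi} give $L^2$ convergence, uniformity and continuity in $m$. The value at $m=1$ is immediate.

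Write $x(K):=\E R_N^2$ for $K$ columns. A new column is independent of the previous maximizer, so $x(K+1)\ge x(K)+1/N$. A maximizer can be chosen as a function of $JJ^T$, and then all columns contribute equally to $x(K)$. Thus $x(K_1)\ge(K_1/K_2)\,x(K_2)$ for $K_1\le K_2$. These two inequalities give the statements about $\alpha$.
\end{proof}

\subsection{An isoperimetric bound on the slope}

Define the replica-symmetric deficit
\[
\Delta(m):=\sqrt\alpha+I(m)-\rho^G(m).
\]
The inequality $\Delta\ge0$ is the usual Gaussian comparison bound. The new point is that $\Delta$ is monotone.

\begin{proposition}\label{prop:slope}
For $0\le m<m'<1$,
\begin{equation}\label{eq:slope}
\rho^G(m')\ge\rho^G(m)-t(m')\,(m'-m).
\end{equation}
Consequently $\Delta$ is nonincreasing and nonnegative on $[0,1]$.
\end{proposition}

\begin{proof}
Fix $\theta>t(m')$. Put $d:=d_N(m)$ and $d':=d_N(m')$, so that $d'<d$ for large $N$. Let $\sigma^*$ maximize
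\[
\mathcal W(\sigma):=\norm{G^T\sigma}-2\theta\,n_-(\sigma)\qquad\text{subject to}\quad d'\le n_-(\sigma)\le d .
\]
For a site $i$ and $x\in\R^K$ define
\[
\mathcal W_i(x):=\max_\tau\Big\{\Big\|x+\sum_{j\ne i}\tau_jG_j\Big\|-2\theta\,n_-(\tau)\Big\},\qquad
h_i(x):=\frac{\mathcal W_i(-x)-\mathcal W_i(x)}2,
\]
where $\tau$ ranges over the configurations of the other sites with $d'\le n_-(\tau)\le d-1$. The function $h_i$ is odd and $1$-Lipschitz, and it does not depend on the row $G_i$. Given the other rows, $h_i(G_i)$ is symmetric and so has median zero. By \ref{T:iso},
\[
\Prob(h_i(G_i)\ge\theta)\le1-\Phi(\theta).
\]

Suppose that $n_-(\sigma^*)>d'$ and $\sigma^*_i=-1$. The restriction of $\sigma^*$ to the other sites is then an admissible $\tau$, so $\mathcal W(\sigma^*)\le\mathcal W_i(-G_i)-2\theta$. Every admissible $\tau$, completed by $\sigma_i=+1$, competes with $\sigma^*$, so $\mathcal W(\sigma^*)\ge\mathcal W_i(G_i)$. Hence $h_i(G_i)\ge\theta$.

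Thus $n_-(\sigma^*)>d'$ forces at least $d'+1$ of the events $\{h_i(G_i)\ge\theta\}$ to occur. Since $d'+1>N(1-m')/2=N(1-\Phi(t(m')))$, Markov's inequality gives
\[
\Prob\big(n_-(\sigma^*)>d'\big)\le\frac{1-\Phi(\theta)}{1-\Phi(t(m'))}<1 .
\]
So, with probability bounded away from zero, the maximum is attained at $n_-=d'$. In that case
\[
R_N(m';G)-2\theta d'/N\ge R_N(m;G)-2\theta d/N .
\]
Both sides converge in probability to constants, whence $\rho^G(m')\ge\rho^G(m)-\theta(m'-m)$. Letting $\theta\downarrow t(m')$ proves~\eqref{eq:slope}.

Summing~\eqref{eq:slope} over finer and finer partitions of $[m,m']$ gives
\[
\rho^G(m')-\rho^G(m)\ge-\int_m^{m'}t(y)\,dy=I(m')-I(m).
\]
So $\Delta$ is nonincreasing on $[0,1)$. It is continuous on $[0,1]$, and $\Delta(1)=0$.
\end{proof}

\subsection{Strictness of the replica-symmetric bound}\label{sec:strict}

The next proof is a zero-temperature form of the de Almeida--Thouless instability~\cite{AT78}. Perturbations near overlap one are also used in~\cite{ACZ20}.

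\begin{proposition}\label{prop:strict}
$\Delta(m)>0$ for every $m\in[0,1)$.
\end{proposition}

\begin{proof}
Fix $B>0$. Let $\Theta$ be the maximum of $Bm+\frac12(\sqrt\alpha+I(m))^2$ over $[0,1]$, attained at $m_B$. We claim that
\begin{equation}\label{eq:claim}
\limsup_{\beta\to\infty}\beta^{-1}A^G(\beta,\beta B)<\Theta .
\end{equation}
The left side is at least $Bm_B+\frac12\rho^G(m_B)^2$, so~\eqref{eq:claim} implies $\Delta(m_B)>0$. As $B\to\infty$ we have $m_B\to1$, and the monotonicity of $\Delta$ then completes the proof.

\emph{Step 1: trial measures.} In Theorem~\ref{thm:ABCHIM} write $\mathsf r=x\sqrt{\beta/\alpha}$. Given $L>0$, $\kappa\ge0$, $\eps\in(0,1)$ and $\beta>\max(L,\kappa)$, take
\[
q:=1-L/\beta,\qquad \zeta:=(\kappa/\beta)\,\delta_{q(1-\eps)}+(1-\kappa/\beta)\,\delta_q .
\]
Put $Z:=\sqrt{1-\eps}\,Y+\sqrt\eps\,Y'$, let $\E'$ integrate over $Y'$ only, and set
\[
\mathcal L(x):=\kappa^{-1}\E\log\E'e^{\kappa|B+xZ|},
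\]
interpreted as $\E|B+xZ|$ when $\kappa=0$. This function is even and convex, hence nondecreasing for $x\ge0$. The Cole--Hopf transformation and $\log\cosh y\le|y|$ give
\[
\beta^{-1}u(0,\beta B)\le\tfrac12Lx^2+\mathcal L(x\sqrt q)\le\tfrac12Lx^2+\mathcal L(x).
\]
We have $D_\zeta(s)=1-s$ for $s\ge q$, and $\beta D_\zeta(qy)=L+\kappa q\min(\eps,1-y)$ for $y\in[0,1]$. Using also $\log x\le x$, the expression in braces in Theorem~\ref{thm:ABCHIM}, divided by $\beta$, is at most
\[
\mathcal P(x;L,\kappa,\eps)+\frac\alpha\beta\Big(x+\frac12\log\frac{e\beta}\alpha\Big),
\]
where
\[
\mathcal P(x;L,\kappa,\eps):=\mathcal L(x)+\frac{(L-1)x^2}2+\frac\alpha2\int_0^1\frac{dy}{L+\kappa\min(\eps,1-y)} .
\]

\emph{Step 2: a strict gain for each $x$.} Let $x>0$ and $L=\sqrt\alpha/x$. With $m=\sm(B/x)$ we have $\E|B+xY|=Bm+xI(m)$. So at $\kappa=0$,
\[
\mathcal P=Bm+x(\sqrt\alpha+I(m))-x^2/2\le\Theta .
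\]
The right derivative of $\mathcal L(x)$ in $\kappa$ at zero is half the mean conditional variance of $|B+xZ|$ given $Y$. With $X:=B/x+\sqrt{1-\eps}\,Y$, this gives
\[
\partial_\kappa\mathcal P\big|_{\kappa=0}=\frac{x^2}2\Big(\frac{\eps^2}2-\E\Big[\big(\E'|X+\sqrt\eps\,Y'|\big)^2-X^2\Big]\Big).
\]
The term in square brackets is nonnegative. On $\{|X|\le\sqrt\eps/2\}$ it is at least $2\eps/\pi-\eps/4\ge\eps/4$. For small $\eps$ this event has probability at least $c\sqrt\eps$, with $c=c(x,B)>0$. So the derivative is negative for small $\eps$, and some choice of $(L,\kappa,\eps)$ gives $\mathcal P<\Theta$. At $x=0$, the choice $L=2$, $\kappa=0$ gives $\mathcal P=B+\alpha/4<\Theta$.

\emph{Step 3: uniformity in $x$.} The choice $L=\frac12$, $\kappa=0$ gives $\mathcal P\le B+x-x^2/4+\alpha$. Thus $\mathcal P+\alpha x\le\Theta-1$ for all $x$ beyond some $x_1$. Each $\mathcal P$ is continuous in $x$. By compactness, finitely many choices of $(L,\kappa,\eps)$ have a minimum that stays uniformly below $\Theta$ on $[0,x_1]$. Letting $\beta\to\infty$ in Step 1 proves~\eqref{eq:claim}.
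\end{proof}

\section{Binary patterns: universality near a stored pattern}\label{sec:univ}

\begin{proposition}\label{prop:univ}
$\rho^R(m)=\rho^G(m)$ for every $m\in\mathcal M_\alpha$.
\end{proposition}

\begin{proof}
Fix $m\in\mathcal M_\alpha$, write $\rho:=\rho^G(m)$, and drop $m$ from $R_N$. Apply Proposition~\ref{prop:extract} to the constraint $\sigma\in S_N(m)$ and use~\eqref{eq:zeroT}. Letting $r\to\infty$ and then $\beta\to\infty$ gives
\[
\lim_{r\to\infty}\limsup_N\big|\E R_N(\varepsilon^{(r)})-\rho^R(m)\big|=0 .
\]
Let $G$ be the Gaussian part of $\varepsilon^{(r)}$, which has $K':=K-r$ columns. Since $R_N(\varepsilon^{(r)})\ge R_N(G)$, we get $\rho^R(m)\ge\rho$. It remains to show that $\limsup_N\E R_N(\varepsilon^{(r)})\le\rho$ for each fixed $r$.

\emph{Step 1: Gaussian columns of larger variance.} Put $s:=\sqrt{\pi/2}$, and realize the $r$ binary columns as the signs of a Gaussian matrix $G'$. They equal $\E[sG'\mid\operatorname{sgn}G']$. By Jensen's inequality,
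\[
\E R_N(\varepsilon^{(r)})\le\E\sup_{(a,u)}\frac1N\max_{\sigma\in S_N(m)}\big\{a\norm{G^T\sigma}+s\,\sigma\cdot G'u\big\},
\]
where $a\ge0$, $u\in\R^r$ and $a^2+\norm u^2=1$. The normalized maximum has variance $O(1/N)$. It is Lipschitz in $(a,u)$ with constant $s(\norm G_\op+\norm{G'}_\op)/\sqrt N$. A finite net therefore reduces the problem to a fixed $(a,u)$. With $b:=s\norm u$, we must show that $\limsup_NW_N\le\rho$, where
\[
W_N:=\frac1N\E\max_{\sigma\in S_N(m)}\big\{a\norm{G^T\sigma}+b\,Y\cdot\sigma\big\}.
\]

\emph{Step 2: Gaussian comparison.} Put $c:=\sqrt{a^2+b^2}$ and $q_0:=2m-1>0$. Any two points of $S_N(m)$ have overlap $Q:=\sigma\cdot\sigma'/N\ge q_0$. For $\sigma\in S_N(m)$ and unit vectors $z\in\R^{K'}$ consider
\[
X(\sigma,z):=a\,\sigma^TGz+b\,Y\cdot\sigma+b\sqrt{q_0N}\,Y'\cdot z,\qquad
X'(\sigma,z):=c\,\sigma^TGz .
\]
The mean squared increment of $X'$ between $(\sigma,z)$ and $(\sigma',z')$ exceeds that of $X$ by
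\[
2Nb^2(Q-q_0)(1-z\cdot z')\ge0 .
\]
By \ref{T:SF}, $N^{-1}\E\sup X\le c\rho+o(1)$.

For a lower bound, take the maximizer $\sigma^*$ in $W_N$, which is independent of $Y'$, and optimize over $z$. The norm $\norm{aG^T\sigma^*+b\sqrt{q_0N}\,Y'}$ has conditional variance at most $b^2q_0N$. Its conditional mean is therefore at least
\[
\big(a^2\norm{G^T\sigma^*}^2+b^2q_0NK'\big)^{1/2}-b\sqrt{q_0N}.
\]
For $y\ge0$ the map $x\mapsto\sqrt{x^2+y}-x$ is nonincreasing, and $\norm{G^T\sigma^*}\le NR_N(G)$. Hence
\[
N^{-1}\E\sup X\ge W_N+\sqrt{a^2\rho^2+b^2q_0\alpha}-a\rho-o(1).
\]

\emph{Step 3: conclusion.} Since $\rho\le\sqrt\alpha+I(m)$, condition~\eqref{eq:M} gives $q_0\alpha\ge(1-s^{-2})\rho^2$. Thus $b^2q_0\alpha\ge(s^2-1)\norm u^2\rho^2=(c^2-1)\rho^2$. Using $a\le1$ and the same monotonicity,
\[
\sqrt{a^2\rho^2+b^2q_0\alpha}-a\rho\ge\rho\big(\sqrt{a^2+c^2-1}-a\big)\ge(c-1)\rho .
\]
Combining the two bounds of Step 2 gives $\limsup_NW_N\le c\rho-(c-1)\rho=\rho$.
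\end{proof}

\section{Binary patterns: conclusion of the proof}\label{sec:closing}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:profile}}]
Multiply $\sigma$ and all the patterns coordinatewise by $\varepsilon^\mu$. This shows that $e^\mu_N(m)$ has the law of $\frac12(1-2d_N(m)/N)^2+\frac12R_N(m;\varepsilon)^2$, where $\varepsilon$ now has $K-1$ columns. Define
\[
e(\alpha,m):=\tfrac12m^2+\tfrac12\rho^R(m)^2 .
\]
Lemma~\ref{lem:rho}, \ref{T:conc} and a union bound over at most $K(N+1)$ spheres give continuity and~\eqref{eq:profconc}.

On $\mathcal M_\alpha$, Proposition~\ref{prop:univ} gives $e_{\RS}-e=\frac12\Delta(2y-\Delta)$, where $y:=\sqrt\alpha+I(m)$ and $0\le\Delta\le y$. On this range the expression is nondecreasing in both $y$ and $\Delta$, and both are nonincreasing in $m$ by Proposition~\ref{prop:slope}. It vanishes at $m=1$, and it is positive for $m<1$ by Proposition~\ref{prop:strict}.
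\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:capacity}}]
By~\eqref{eq:profconc}, there is a barrier at $(m_-,m_+)$ as soon as $e(\alpha,m_+)>e(\alpha,m_-)$.

\emph{Step 1: the replica-symmetric profile.} At $m=\sm(t)$,
\begin{equation}\label{eq:RSslope}
\partial_me_{\RS}=m-t\big(\sqrt\alpha+2\phi(t)\big)=t\big(\chi(t)-\sqrt\alpha\big).
\end{equation}
The function $t^2\chi'(t)=2t(1+t^2)\phi(t)-\sm(t)$ has derivative $2t^2(2-t^2)\phi(t)$. It vanishes at $0$, tends to $-1$ at infinity, and is positive at $t=2$ because $20\phi(2)>1$. So $\chi$ increases up to a point $t_*>2$ and then decreases to zero.

Let $\alpha\le\alpha_{\AGS}$, $t=t_\alpha\ge t_*$ and $m=\sm(t)$. Then $\sqrt\alpha+I(m)=m/t$ and $\sqrt\alpha=(1-\lambda)m/t$, where
\[
\lambda:=2t\phi(t)/\sm(t)\le4\phi(2)/\sm(2)<0.23 .
\]
Since $2m-1>0.9$, we have $(2m-1)(1-\lambda)^2>0.53>1-2/\pi$. So $\sm(t_\alpha)$ lies in the interior of $\mathcal M_\alpha$.

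\emph{Step 2: $\alpha<\alpha_{\AGS}$.} Take $m_+:=\sm(t_\alpha)$ and any $m_-\in\mathcal M_\alpha$ with $\sm(t_*)<m_-<m_+$. By~\eqref{eq:RSslope}, $e_{\RS}$ is strictly increasing on $[m_-,m_+]$. By Theorem~\ref{thm:profile}, so is $e$. This gives the barrier, and~\eqref{eq:profconc} gives the bound on the overlap in (b).

\emph{Step 3: $\alpha\ge\alpha_{\AGS}$.} First let $\alpha=\alpha_{\AGS}$ and $m_-:=\sm(t_*)$. On $[m_-,1]$ we have $\rho^R=\rho^G=:\rho$. Proposition~\ref{prop:strict} gives
\[
\rho(m_-)<\sqrt\alpha+I(m_-)=m_-/t_* .
\]
For $m_+\in(m_-,1)$, convexity of the square and~\eqref{eq:slope} give
\[
e(\alpha,m_+)-e(\alpha,m_-)\ge\big(m_--\rho(m_-)\,t(m_+)\big)(m_+-m_-).
\]
The right side is positive when $m_+$ is close to $m_-$. Since $e$ is continuous in $\alpha$, the same pair $(m_-,m_+)$ works for all $\alpha$ in some interval $[\alpha_{\AGS},\alpha_1)$. In all cases $(1-m_-)/2<1-\Phi(2)<0.023$. This proves (a).

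\emph{Step 4: part \textup{(c)}.} Let $m:=\sm(1.8)=0.92813\ldots$, so that $I(m)=0.15790\ldots$ and $(1-m)/2<0.036$. For $\alpha=0.129$ we have
\[
(\sqrt\alpha+I(m))^2<0.2674,\qquad m^2<0.8615,\qquad (2m-1)\alpha>0.11 .
\]
As $(1-2/\pi)\cdot0.2674<0.1$, the point $m$ belongs to $\mathcal M_\alpha$. Hence
\[
2e(\alpha,m)\le2e_{\RS}(\alpha,m)<1.1289<1+\alpha=2e(\alpha,1).
\]
By Lemma~\ref{lem:rho}, $e(\alpha,m)-e(\alpha,1)$ is nondecreasing in $\alpha$. So it is negative for all $\alpha\le0.129$.
\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{cor:meta}}]
Let $\omega$ be the Gibbs measure. By~\eqref{eq:barrier},
\[
\omega(S^\mu_N(m_-))/\omega(B^\mu_N)\le2^Ne^{-\beta\eta N}\le e^{-\beta\eta N/2}.
\]
By stationarity, the law of the chain at any time is bounded by $\omega/\omega(B^\mu_N)$. To leave the ball within $T$ steps, the chain must be on $S^\mu_N(m_-)$ at one of the times $0,\dots,T-1$.
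\end{proof}

\begin{remark}
Parts (b) and (c) of Theorem~\ref{thm:capacity}, and hence retrieval for all $\alpha<\alpha_{\AGS}$, do not need Theorems~\ref{thm:CHI} and~\ref{thm:ABCHIM}. By~\eqref{eq:equi}, the mean profiles converge uniformly along subsequences. Propositions~\ref{prop:slope} and~\ref{prop:univ} hold for all such limits, and the resulting lower bounds on the barrier depend only on $e_{\RS}$.
\end{remark}

\section{Discussion}\label{sec:discussion}

Theorem~\ref{thm:main} determines exactly which i.i.d.\ pattern laws give a finite limiting pressure. It also separates the pattern law from the spin-glass part of the problem, which is contained in $\cG$. We have described $\cG$ only as a limit of the values $\ell(w)$, and these are limits of values identified in~\cite{CHI}. We have not written $\cG$ in Parisi form. For the unconstrained binary model at zero field, the formula of~\cite{ABCHIM} is more explicit than~\eqref{eq:main}.

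Theorem~\ref{thm:capacity} proves the retrieval half of the zero-temperature prediction of~\cite{AGS85,AGS87}. It also shows that the replica-symmetric value is not the exact threshold, as predicted in~\cite{CAG86,SK94}. We do not estimate $\alpha_1-\alpha_{\AGS}$, and we do not show that the wells disappear at larger loads. For $\alpha>0.129$ we do not prove that the dynamics started at the pattern itself stays in the well. At positive temperature we obtain metastability only for large $\beta$. Reaching the full retrieval line of~\cite{AGS87} by this method would require a bound on the cavity field that accounts for thermal averaging.

\begin{thebibliography}{99}

\bibitem{ABCHIM} A.~Ali, J.~Boursier, H.-B.~Chen, F.-H.~Ho, V.~Issa and J.-C.~Mourrat, \emph{Free energy of the Hopfield model}, arXiv:2611.03306.

\bibitem{AT78} J.~R.~L.~de Almeida and D.~J.~Thouless, \emph{Stability of the Sherrington--Kirkpatrick solution of a spin glass model}, J. Phys. A 11 (1978).

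\bibitem{AGS85} D.~J.~Amit, H.~Gutfreund and H.~Sompolinsky, \emph{Storing infinite numbers of patterns in a spin-glass model of neural networks}, Phys. Rev. Lett. 55 (1985).

\bibitem{AGS87} D.~J.~Amit, H.~Gutfreund and H.~Sompolinsky, \emph{Statistical mechanics of neural networks near saturation}, Ann. Physics 173 (1987).

\bibitem{ACZ20} A.~Auffinger, W.-K.~Chen and Q.~Zeng, \emph{The SK model is full-step replica symmetry breaking at zero temperature}, Comm. Pure Appl. Math. 73 (2020).

\bibitem{BD} A.~Barra and F.~Durante, \emph{Existence of the thermodynamic limit for the Hopfield model}, arXiv:2610.41938.

\bibitem{BLM13} S.~Boucheron, G.~Lugosi and P.~Massart, \emph{Concentration Inequalities}, Oxford University Press, 2013.

\bibitem{BM} J.~Boursier and J.-C.~Mourrat, \emph{Free energy of non-convex multi-species Ising spin glasses with external fields}, arXiv:2610.18350.

\bibitem{CCM} F.~Camilli, P.~Contucci and E.~Mingione, \emph{The solution of the Hopfield model with Gaussian patterns}, arXiv:2610.32618.

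\bibitem{CHI} H.-B.~Chen, F.-H.~Ho and V.~Issa, \emph{A formula for the free energy of non-convex vector spin glasses}, arXiv:2610.18744, version of 4 October 2026.

\bibitem{CI} H.-B.~Chen and V.~Issa, \emph{Parisi formula and large deviations for mean-field spin glasses with Mattis interactions}, arXiv:2603.12033.

\bibitem{CAG86} A.~Crisanti, D.~J.~Amit and H.~Gutfreund, \emph{Saturation level of the Hopfield model for neural network}, Europhys. Lett. 2 (1986).

\bibitem{FST01} J.~Feng, M.~Shcherbina and B.~Tirozzi, \emph{On the critical capacity of the Hopfield model}, Comm. Math. Phys. 216 (2001).

\bibitem{GT02} F.~Guerra and F.~L.~Toninelli, \emph{The thermodynamic limit in mean field spin glass models}, Comm. Math. Phys. 230 (2002).

\bibitem{Hop82} J.~J.~Hopfield, \emph{Neural networks and physical systems with emergent collective computational abilities}, Proc. Natl. Acad. Sci. USA 79 (1982).

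\bibitem{LT91} M.~Ledoux and M.~Talagrand, \emph{Probability in Banach Spaces}, Springer, 1991.

\bibitem{Lou97} D.~Loukianova, \emph{Lower bounds on the restitution error in the Hopfield model}, Probab. Theory Related Fields 107 (1997).

\bibitem{New88} C.~M.~Newman, \emph{Memory capacity in neural network models: rigorous lower bounds}, Neural Networks 1 (1988).

\bibitem{OAI} OpenAI, \emph{All-temperature pressure for orthogonally invariant Ising spin glasses}, preprint, 2026, github.com/openai/math.

\bibitem{RV18} E.~Rebrova and R.~Vershynin, \emph{Norms of random matrices: local and global problems}, Adv. Math. 324 (2018).

\bibitem{SK94} H.~Steffan and R.~K\"uhn, \emph{Replica symmetry breaking in attractor neural network models}, Z. Phys. B 95 (1994).

\bibitem{Sto24} M.~Stojnic, \emph{Capacity of the Hebbian-Hopfield network associative memory}, arXiv:2403.01907.

\bibitem{Tal98} M.~Talagrand, \emph{Rigorous results for the Hopfield model with many patterns}, Probab. Theory Related Fields 110 (1998).

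\bibitem{Ver18} R.~Vershynin, \emph{High-Dimensional Probability}, Cambridge University Press, 2018.

\end{thebibliography}

\end{document}
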